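# Incremental medians without bidding: an 8/3-competitive algorithm by eigenvector sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The incremental (or online) median problem asks for one ordering of facilities whose first $k$ entries are a good $k$-median solution for every $k$. Since 2006, the best randomized competitive ratio has been $2e\approx5.44$. It comes from a reduction to online bidding and requires exact $k$-median solutions. We give an $8/3$-competitive algorithm that can be implemented in polynomial time with an arbitrarily small loss. It samples each new center from the Perron eigenvector of the matrix of pairwise savings. The same algorithm has ratio $1+2\sqrt2$ when customer locations need not be available as facilities, and ratio below $9.9$ for Euclidean $k$-means. We also show that randomized ratio $2$ is impossible for medians.

## 1. Introduction

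Let $X$ be a set of $n$ distinct *customers* in a metric space, with weights $w_x>0$. Let $F$ be a set of *facilities* in the same space, either finite or all of Euclidean space. For $p\ge1$ define

$$\operatorname{cost}(S)=\sum_{x\in X}w_x\,d(x,S)^p,\qquad \operatorname{opt}_k=\min_{S\subseteq F,\ 1\le|S|\le k}\operatorname{cost}(S).$$

The case $p=1$ is $k$-median and the case $p=2$ is $k$-means.

An incremental algorithm outputs a list of facilities without knowing $k$. Let $F_k$ consist of its first $k$ entries, or the whole list if it is shorter. The algorithm is *$\alpha$-competitive* if, on every instance,

$$\mathbb E\operatorname{cost}(F_k)\le\alpha\operatorname{opt}_k\qquad\text{for all }k\ge1.$$

In the original model of Mettu and Plaxton [11], a facility may be opened at any point, so $X\subseteq F$. We also treat arbitrary $F$.

### Previous results

Mettu and Plaxton gave the first constant ratio for incremental medians, about $30$. Chrobak, Kenyon, Noga and Young [3], and independently Lin, Nagarajan, Rajaraman and Williamson [9], obtained ratio $8\beta$ deterministically and $2e\beta$ with randomization, given a $\beta$-approximation for $k$-median. The factor $e$ is the optimal randomized ratio of online bidding [3]. Chrobak and Hurand [2] improved the deterministic bound to $2+4\sqrt2\approx7.66$, with unlimited running time, and proved a deterministic lower bound of $2.01$.

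In polynomial time, Lin et al. obtained randomized ratio $4e\approx10.87$. The recently announced $(1+2/e+\varepsilon)$-approximation for $k$-median [12] lowers this to $2e+4+\varepsilon\approx9.44$.

Degryse, Zaakour, Dürr and Angelopoulos [4] extended the reduction to the setting where $k$ is predicted. A $C$-consistent, $R$-robust bidding strategy gives ratio $2\beta C$ at the predicted $k$ and $2\beta R$ at every $k$. They determined the optimal tradeoff between $C$ and $R$ for $R\ge2/\ln2$, and Lee, Lee, Lee, Shin and Yun [8] determined it for all $R\ge e$. Better bidding strategies therefore cannot improve these guarantees.

### New results

All our upper bounds concern one algorithm, *Perron sampling*, defined in Section 2. It uses neither bidding nor an offline clustering algorithm.

**Theorem 1 (medians).** For $p=1$, Perron sampling is $8/3$-competitive when $X\subseteq F$. It is $(1+2\sqrt2)$-competitive for arbitrary $F$.

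**Theorem 2 (means).** Suppose $X\subseteq F$. For $p=2$, Perron sampling is $(5+2\sqrt6)$-competitive in Euclidean space of any dimension, and $(10+4\sqrt6)$-competitive in every metric. For every $p\ge1$ it is $4^{p+1}$-competitive.

For $p\in\{1,2\}$ and rational input, these ratios are achieved up to an additive $\varepsilon$ in expected time polynomial in the input size and $\log(1/\varepsilon)$.

**Theorem 3 (lower bound).** For $p=1$, no randomized algorithm is $2.002$-competitive, even when $X\subseteq F$ and running time is unlimited.

The table compares these results with the best previous bounds known to us.

| Randomized incremental median | Previous | New, $X\subseteq F$ | New, any $F$ |
|---|---|---|---|
| Upper bound, unlimited time | $5.44$ [3, 9] | $2.667$ | $3.829$ |
| Upper bound, polynomial time | $10.87$ [9]; $9.44$ using [12] | $2.667$ | $3.829$ |
| Lower bound | $2$ | $2.002$ | $2.002$ |

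For $k$-means, larger constant ratios follow from the methods of [9, 11]. The widely used incremental rule $k$-means++ has ratio $\Theta(\log k)$ [1], with upper bound $5(\ln k+2)$ [10]. Our Euclidean bound is smaller than that for every $k$.

**Consequence for predictions.** In the model of [4], where $X=F$, our ratio is less than half the best robustness guarantee that the reduction provides. Whenever $\beta\ge4/3$, which includes all known polynomial-time algorithms, it also beats the guarantee $2\beta C$ for a *perfect* prediction.

Moreover, predictions can gain at most a further factor $4/3$ when $X\subseteq F$. Consider a unit star with $n$ unit-weight customers at the leaves, the example behind the lower bound of $2$ [11]. Since $\operatorname{opt}_n=0$, an algorithm with finite robustness must list the leaves first. Its ratio at $k=1$ is then $2-2/n$, whatever the prediction.

We do not determine the exact randomized ratio, and we do not improve the deterministic upper bound.

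### The idea

The rule $k$-means++ samples a customer in proportion to its current cost. We sample a customer in proportion to the *expected decrease* in its cost caused by that same sample. This self-referential condition is an eigenvector equation.

The eigenvalue serves as a price for a facility. The equation says that, in expectation, each extra sample in an optimal cluster is paid for by the decrease in that cluster's cost. Since the eigenvalue is the largest one, it also bounds the excess cost of every cluster that has received no sample. After $k$ samples, there are at least as many extra samples as missed clusters.

Counting extra samples against missed clusters comes from the analysis of $k$-means++ [1]. Pricing facilities and proving one inequality per cluster comes from Lagrangian relaxation and dual fitting [6, 7]. To our knowledge, the sampling rule and the certificates used to analyze it are new.

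## 2. The algorithm

Write $u_+=\max(u,0)$, and let $\rho(M)$ denote the spectral radius of $M$. We use three standard facts about a nonnegative square matrix $M$ [5, Chapter 8].

* **(P1)** There is a probability vector $\pi$ with $M\pi=\rho(M)\pi$.
* **(P2)** If $0\le M'\le M$ entrywise, then $\rho(M')\le\rho(M)$.
* **(P3)** If $\theta\ge0$, $\theta\ne0$ and $\theta^{\mathsf T}M\ge r\theta^{\mathsf T}$, then $\rho(M)\ge r$.

For each customer $y$, fix a nearest facility $f(y)$. If $X\subseteq F$, then $f(y)=y$. Put

$$\kappa(x,y)=d(x,f(y))^p.$$

For $D\in\mathbb R_{\ge0}^X$, define the *savings matrix*

$$M(D)_{xy}=w_x\bigl(D_x-\kappa(x,y)\bigr)_+ .$$

> **Perron sampling.** Set every coordinate of $D^0$ to $\max_{x,y}\kappa(x,y)$. For $j=0,\dots,n-1$:
>
> 1. Let $\lambda_j=\rho(M(D^j))$. Find a probability vector $\pi^j$ with $M(D^j)\pi^j=\lambda_j\pi^j$.
> 2. Sample a customer $y_{j+1}$ from $\pi^j$.
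> 3. Set $D^{j+1}_x=\min\{D^j_x,\kappa(x,y_{j+1})\}$ for all $x$.
>
> Output $f(y_1),\dots,f(y_n)$ with repetitions removed, followed by the rest of $f(X)$.

Also put $\lambda_n=\rho(M(D^n))$.

If $k\ge n$, then $F_k$ contains a nearest facility of every customer and is optimal. We therefore assume $1\le k<n$ from now on. Then $D^k_x=d(x,\{f(y_1),\dots,f(y_k)\})^p$, so

$$\operatorname{cost}(F_k)\le\sum_xw_xD^k_x. \tag{1}$$

Call a vector $D\ge0$ *admissible* if $x\mapsto D_x^{1/p}$ is $1$-Lipschitz. Every $D^j$ is admissible.

To cover finite precision as well, we analyze any rule that chooses $\lambda_j$ and $\pi^j$ from the first $j$ samples and satisfies, for some $\delta\ge0$,

$$\lambda_j\ge\rho(M(D^j)),\qquad \lambda_{j+1}\le\lambda_j, \tag{2}$$

$$0\le e^j_x\le\delta,\qquad\text{where } e^j_x:=\lambda_j\pi^j_x-(M(D^j)\pi^j)_x. \tag{3}$$

By (P1) and (P2), the exact algorithm satisfies these conditions with $\delta=0$.

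Let $\mathbb E_j$ denote expectation conditional on the first $j$ samples. By the definition of the savings matrix, $\mathbb E_j[w_x(D^j_x-D^{j+1}_x)]=(M(D^j)\pi^j)_x$. Hence, for every customer $x$,

$$\mathbb E_j\Bigl[w_xD^{j+1}_x+\lambda_j\mathbf 1\{y_{j+1}=x\}\Bigr]=w_xD^j_x+e^j_x. \tag{4}$$

## 3. An inequality for one cluster

Fix a nonempty set $K\subseteq X$. Identity (4) will pay for all samples in $K$ after the first. The first sample is harder to control, because its conditional distribution can be concentrated on outliers of $K$. We handle it by reweighting $K$ as the price falls. The reweighting is used only in the analysis.

**Definition.** A *certificate of value $B$* for $K$ assigns to each $\lambda\ge0$ a nonzero vector $\theta^\lambda\in\mathbb R_{\ge0}^K$ and a real number $b^\lambda$, with the following two properties.

* **(C1)** For every $y\in K$ with $\theta^\lambda_y>0$,
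$$\sum_{x\in K}w_x\theta^\lambda_x\,\kappa(x,y)\le b^\lambda+\lambda(1-\theta^\lambda_y).$$

* **(C2)** For every admissible $D$, the function
$$\Phi(\lambda,D):=b^\lambda+\sum_{x\in K}w_x(1-\theta^\lambda_x)D_x$$
is nondecreasing in $\lambda$ and is at most $B$.

**Lemma 4.** Given a certificate, if $\lambda\ge\rho(M(D))$, then

$$\sum_{x\in K}w_x\theta^\lambda_xD_x\le b^\lambda+\lambda.$$

*Proof.* Write $\theta=\theta^\lambda$ and extend it by zero outside $K$. Suppose the left side equals $b^\lambda+\lambda+g$ with $g>0$. For every $y$ with $\theta_y>0$, (C1) gives

$$(\theta^{\mathsf T}M(D))_y\ge\sum_{x\in K}w_x\theta_x\bigl(D_x-\kappa(x,y)\bigr)\ge\lambda\theta_y+g.$$

The other coordinates of $\theta^{\mathsf T}M(D)$ are nonnegative. Thus

$$\theta^{\mathsf T}M(D)\ge\bigl(\lambda+g/\|\theta\|_\infty\bigr)\theta^{\mathsf T}.$$

By (P3), $\rho(M(D))>\lambda$, a contradiction. ∎

Let $N_j(K)$ be the number of indices $i\le j$ with $y_i\in K$.

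**Lemma 5.** If $K$ has a certificate of value $B$, then

$$\mathbb E\Bigl[\sum_{x\in K}w_xD^k_x+\lambda_k\bigl(N_k(K)-1\bigr)\Bigr]\le B+k|K|\delta. \tag{5}$$

*Proof.* Write $N_j=N_j(K)$ and define

$$U_j=\begin{cases}\Phi(\lambda_j,D^j)&\text{if }N_j=0,\\[2pt] \sum_{x\in K}w_xD^j_x+\lambda_j(N_j-1)&\text{if }N_j\ge1.\end{cases}$$

By (C2), $U_0\le B$. The random variable in (5) is at most $U_k$: they are equal if $N_k\ge1$, and the inequality is Lemma 4 if $N_k=0$. It remains to show that $\mathbb E_jU_{j+1}\le U_j+|K|\delta$.

*Case 1: $N_j\ge1$.* Since $\lambda_{j+1}\le\lambda_j$ and $N_{j+1}\ge1$,

$$U_{j+1}\le\sum_{x\in K}w_xD^{j+1}_x+\lambda_j(N_j-1)+\lambda_j\mathbf 1\{y_{j+1}\in K\}.$$

Summing (4) over $x\in K$ gives the claim.

*Case 2: $N_j=0$.* Abbreviate $\lambda=\lambda_j$, $\theta=\theta^\lambda$, $y=y_{j+1}$ and $D'=D^{j+1}$. We claim that for every outcome $y$,

$$U_{j+1}\le b^\lambda+\sum_{x\in K}(1-\theta_x)\bigl(w_xD'_x+\lambda\mathbf 1\{y=x\}\bigr). \tag{6}$$

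If $y\notin K$, this reads $\Phi(\lambda_{j+1},D')\le\Phi(\lambda,D')$, which follows from (C2).

If $y\in K$, then $U_{j+1}=\sum_{x\in K}w_xD'_x$, and (6) is equivalent to

$$\sum_{x\in K}w_x\theta_xD'_x\le b^\lambda+\lambda(1-\theta_y).$$

When $\theta_y>0$, this follows from (C1) and $D'_x\le\kappa(x,y)$. When $\theta_y=0$, it follows from Lemma 4 and $D'\le D^j$. This proves (6).

Taking expectations in (6) and using (4),

$$\mathbb E_jU_{j+1}\le U_j+\sum_{x\in K}(1-\theta_x)e^j_x\le U_j+|K|\delta,$$

because $\theta_x\ge0$ and $0\le e^j_x\le\delta$. ∎

**Corollary 6.** Suppose that, for every nonempty $K\subseteq X$ and every $o\in F$, the set $K$ has a certificate of value at most $\alpha\sum_{x\in K}w_xd(x,o)^p$. Then

$$\mathbb E\operatorname{cost}(F_k)\le\alpha\operatorname{opt}_k+n^2\delta.$$

*Proof.* Partition $X$ into the at most $k$ nonempty clusters of an optimal solution. For every outcome, $\sum_K(N_k(K)-1)\ge0$ and $\lambda_k\ge0$. Sum (5) over the clusters and use (1). ∎

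**Conventions for the next two sections.** Rescaling the weights or the costs rescales $\lambda$, $b^\lambda$ and $B$ by a common factor. So when constructing a certificate, we may assume that $K$ has total weight $1$. We write $\langle g\rangle=\sum_{x\in K}w_xg_x$ and omit the superscript $\lambda$.

For $u,\lambda\ge0$ put $[u]_\lambda=\min\{1,u/\lambda\}$, where $[0]_0=0$ and $[u]_0=1$ for $u>0$. This quantity is nonincreasing in $\lambda$, and

$$\lambda[u]_\lambda\le u,\qquad\text{with equality whenever }[u]_\lambda<1. \tag{7}$$

## 4. Medians: proof of Theorem 1

Let $p=1$. Fix $K$ and $o\in F$, and put $c_x=d(x,o)$. Set $a=1$ if $X\subseteq F$, and $a=2$ otherwise. Since $d(y,f(y))\le(a-1)c_y$, the triangle inequality gives

$$\kappa(x,y)\le c_x+ac_y. \tag{8}$$

We construct a certificate of value at most $(1+a+z)\langle c\rangle$, where

$$z=\frac{2\sqrt a}{2+\sqrt a}.$$

The factor $1+a+z$ equals $8/3$ for $a=1$ and $1+2\sqrt2$ for $a=2$. Theorem 1 then follows from Corollary 6 with $\delta=0$.

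If $c$ is constant on $K$, take $\theta\equiv1$ and $b=B=(1+a)\langle c\rangle$. Otherwise, rescale so that $\langle c\rangle=1$ and define

$$g=\langle(1-c)_+\rangle=\langle(c-1)_+\rangle>0,\qquad \nu_x=\frac{(1-c_x)_+}{g},\qquad m=\langle\nu c\rangle.$$

Then $\langle\nu\rangle=1$ and $0\le m<1$. Let $Q(t)$ be the total weight of $\{x\in K:c_x>t\}$.

**Lemma 7.** For every $t\ge1$, the set $K$ has a certificate of value $B=1+at+2mQ(t)$.

*Proof.* As $\lambda$ falls, we move weight from the customers beyond distance $t$ to the distribution $\nu$. Define

$$\eta_x=[a(c_x-t)_+]_\lambda,\qquad q=\langle\eta\rangle,$$

$$\theta_x=1-\eta_x+q\nu_x,\qquad b=B-\langle\eta c\rangle-qm.$$

Then $\theta\ge0$, $\langle\theta\rangle=1$ and $q\le Q(t)$.

*Verification of (C2).* Substitution gives

$$\Phi(\lambda,D)=B-\sum_{x\in K}w_x\eta_x\bigl(c_x+m+\langle\nu D\rangle-D_x\bigr).$$

An admissible $D$ satisfies $D_x\le c_x+c_{x'}+D_{x'}$ for all $x,x'\in K$. Averaging over $x'$ with weights $w_{x'}\nu_{x'}$ shows that each expression in parentheses is nonnegative. These expressions do not depend on $\lambda$, while $\eta_x$ is nonnegative and nonincreasing in $\lambda$. This proves (C2).

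*Verification of (C1).* By (7), $\lambda q\le a\langle(c-t)_+\rangle\le ag$. We first show that

$$ac_y+\lambda(\theta_y-1)\le at\qquad\text{whenever }\theta_y>0. \tag{9}$$

If $c_y\le t$, then $\eta_y=0$, and the left side is

$$ac_y+\lambda q\nu_y\le ac_y+a(1-c_y)_+=a\max\{c_y,1\}\le at.$$

If $c_y>t$, then $\nu_y=0$, so $\theta_y>0$ implies $\eta_y<1$. By (7), $\lambda\eta_y=a(c_y-t)$, and (9) holds with equality.

Now (8), (9) and $\langle\theta\rangle=1$ give

$$\begin{aligned}
\langle\theta\,\kappa(\cdot,y)\rangle+\lambda(\theta_y-1)&\le\langle\theta c\rangle+at\\
&=1-\langle\eta c\rangle+qm+at\\
&=b-2m\bigl(Q(t)-q\bigr)\le b.
\end{aligned}$$

This is (C1). ∎

**Lemma 8.** Some $t\ge1$ satisfies $a(t-1)+2mQ(t)\le z$.

*Proof.* If $m=0$, take $t=1$. Otherwise, suppose that no such $t$ exists. Then $Q(1+s)>(z-as)/(2m)$ for all $s\ge0$, so

$$g=\int_0^\infty Q(1+s)\,ds>\int_0^{z/a}\frac{z-as}{2m}\,ds=\frac{z^2}{4am}.$$

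On the other hand, $\langle(1-c)_+^2\rangle=g\langle\nu(1-c)\rangle=g(1-m)$. The support of $(1-c)_+$ has weight at most $1-Q(1)$. By Cauchy–Schwarz, $g^2\le g(1-m)(1-Q(1))$. Since $Q(1)>z/(2m)$,

$$g\le(1-m)\Bigl(1-\frac z{2m}\Bigr).$$

Combining the two bounds on $g$ and using $uv\le(u+v)^2/4$, we obtain

$$z^2<a(2-2m)(2m-z)\le\frac{a(2-z)^2}{4}.$$

By the definition of $z$, the right side equals $z^2$, a contradiction. ∎

For this $t$, the certificate of Lemma 7 has value at most $1+a+z$. This completes the proof of Theorem 1. ∎

## 5. Means: proof of Theorem 2

Here $X\subseteq F$, so $\kappa(x,y)=d(x,y)^p$. Put $A=2^{p-1}$, so that $(u+v)^p\le A(u^p+v^p)$ for $u,v\ge0$. Fix $K$ and $o\in F$, and let $\mu=\langle d(\cdot,o)^p\rangle$.

We first choose a number $h$ and a function $H$ on $K$ with

$$\langle\kappa(\cdot,y)\rangle\le H_y,\qquad H_y\ge h,\qquad\langle H\rangle=2h. \tag{10}$$

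* In a general metric, take $h=A\mu$ and $H_y=h+A\,d(y,o)^p$.
* In Euclidean space with $p=2$, let $\bar x$ be the weighted centroid of $K$. Take $h=\langle\|\cdot-\bar x\|^2\rangle\le\mu$ and $H_y=h+\|y-\bar x\|^2$. The first relation in (10) is then an equality.

If $h=0$, then $\theta\equiv1$ and $b=0$ form a certificate of value $0$. Otherwise, rescale so that $h=1$.

Every admissible $D$ satisfies $D_y\le A(D_x+\kappa(x,y))$. Averaging over $x\in K$ gives

$$D_y\le A\langle D\rangle+AH_y\qquad(y\in K). \tag{11}$$

In this section, let $Q(t)$ be the weight of $\{y\in K:H_y>t\}$, and let $I(t)=\langle(H-t)_+\rangle$.

**Lemma 9.** The set $K$ has a certificate of value $B>0$ if some $t>0$ satisfies

$$t+2A\,I(t)+A(t+B)Q(t)\le B. \tag{12}$$

*Proof.* Write $Q=Q(t)$ and $I=I(t)$. Condition (12) implies $AQ<1$. Define

$$\zeta_x=[(H_x-t)_+]_\lambda,\qquad s=\frac1{1-A\langle\zeta\rangle},\qquad\eta_x=s\zeta_x,$$

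$$\theta_x=s(1-\zeta_x)=1+A\langle\eta\rangle-\eta_x,\qquad b=B-A\langle\eta H\rangle.$$

Since $\langle\zeta\rangle\le Q<1/A$, we have $1\le s\le1/(1-AQ)$, and $\theta$ is nonnegative and nonzero. Both $s$ and $\zeta_x$ are nonincreasing in $\lambda$, so $\eta_x$ is too. Substitution gives

$$\Phi(\lambda,D)=B-\sum_{x\in K}w_x\eta_x\bigl(A\langle D\rangle+AH_x-D_x\bigr),$$

and (C2) follows from (11).

If $\theta_y>0$, then $\zeta_y<1$, so $\lambda\zeta_y=(H_y-t)_+$ by (7). Also $\theta\le s$ and $\lambda\langle\zeta\rangle\le I$. Therefore

$$\langle\theta\,\kappa(\cdot,y)\rangle+\lambda(\theta_y-1)\le sH_y+sAI-s(H_y-t)_+\le s(t+AI).$$

Finally, $\langle\eta H\rangle\le s(I+tQ)$, so by (12),

$$s(t+AI)+A\langle\eta H\rangle\le\frac{t+2AI+AtQ}{1-AQ}\le B.$$

Thus $s(t+AI)\le b$, which proves (C1). ∎

**The case $p=2$.** Here $A=2$. Let $B=5+2\sqrt6$, so that $(B-1)^2=8B$. Suppose that (12) fails for every $t\in[1,B]$.

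The function $I$ is nonnegative and absolutely continuous, with $I'=-Q$ almost everywhere. By (10), $I(1)=1$. For almost every $t\in[1,B]$, the failure of (12) gives

$$-\frac{d}{dt}\,\frac{I(t)}{(t+B)^2}=\frac{(t+B)Q(t)+2I(t)}{(t+B)^3}>\frac{B-t}{2(t+B)^3}.$$

Integrating over $[1,B]$,

$$\frac1{(1+B)^2}>\int_1^B\frac{B-t}{2(t+B)^3}\,dt=\frac{(B-1)^2}{8B(1+B)^2}=\frac1{(1+B)^2},$$

a contradiction. Undoing the scaling, $K$ has a certificate of value $(5+2\sqrt6)h$. We have $h\le\mu$ in Euclidean space and $h=2\mu$ in a general metric.

**General $p$.** Take $t=4A$ and $B=16A$. Since $I(t)+tQ(t)\le\langle H\rangle=2$, we have

$$t+2AI(t)+AtQ(t)\le8A,\qquad ABQ(t)\le8A.$$

So (12) holds. Undoing the scaling, the certificate has value $16Ah=4^{p+1}\mu$.

Corollary 6 now gives all parts of Theorem 2. ∎

## 6. Polynomial-time implementation

An exact Perron vector may be irrational. We show how to satisfy (2) and (3) with rational arithmetic, for any rational $\delta>0$.

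Write $M=M(D^j)$ and $\rho=\rho(M)$, and let $v$ be a probability vector with $Mv=\rho v$. For $\lambda\ge0$, we have $\lambda>\rho$ if and only if the inverse $R=(\lambda\,\mathrm{Id}-M)^{-1}$ exists and is nonnegative. Indeed, if $\lambda>\rho$, then $R=\sum_{i\ge0}\lambda^{-i-1}M^i\ge0$. Conversely, if $R\ge0$, then $v=(\lambda-\rho)Rv$ forces $\lambda>\rho$.

Binary search with exact matrix inversion therefore finds the least multiple of $\delta$ that is strictly greater than $\rho$. Call it $\lambda_j$. Condition (2) follows from (P2).

Let $R=(\lambda_j\mathrm{Id}-M)^{-1}$, let $Z$ be the sum of its entries, and set $\pi^j=R\mathbf 1/Z$. This is a probability vector, and

$$\lambda_j\pi^j-M\pi^j=\frac{\mathbf 1}{Z},\qquad Z\ge\|Rv\|_1=\frac1{\lambda_j-\rho}\ge\frac1\delta.$$

So (3) holds.

Let $d_{\min}$ be the least distance between distinct customers. For $k<n$, two customers share a facility in an optimal solution, so $\operatorname{opt}_k\ge w_{\min}(d_{\min}/2)^p$. Choose

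$$\delta=\frac{\varepsilon\,w_{\min}(d_{\min}/2)^p}{n^2}.$$

Corollary 6 then gives ratio $\alpha+\varepsilon$ for all $k<n$, and the output is optimal for $k\ge n$.

Every $D^j_x$ is one of the values $\kappa(\cdot,\cdot)$, so bit lengths do not grow from round to round. Each round takes time polynomial in the input size and $\log(1/\varepsilon)$. Exact sampling from the rational vector $\pi^j$ takes expected polynomial time.

## 7. The lower bound: proof of Theorem 3

Take six groups $Y_1,Y_2,Y_3,Z_1,Z_2,Z_3$ of $N$ customers each. Each customer in a $Y$-group has weight $12/N$, and each customer in a $Z$-group has weight $1/N$. The facilities are the customers and five additional points:

* a point $u$, joined to every $Y$-customer by an edge of length $60$;
* a point $v$, joined to every $Z$-customer by an edge of length $61$;
* for $i=1,2,3$, a point $o_i$, joined to each customer of $Y_i$ by an edge of length $59$ and to each customer of $Z_i$ by an edge of length $61$.

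Use the shortest-path metric. The distances between distinct customers are as follows, where $i\ne j$.

| Within $Y_i$ | $Y_i$ to $Y_j$ | $Y_i$ to $Z_i$ | Two $Z$-customers | $Y_i$ to $Z_j$ |
|---|---|---|---|---|
| 118 | 120 | 120 | 122 | 240 |

The solutions $\{u,v\}$ and $\{o_1,o_2,o_3\}$ give

$$\operatorname{opt}_2\le2343,\qquad\operatorname{opt}_3\le2307.$$

Since $\operatorname{opt}_{6N}=0$, a competitive algorithm lists the $6N$ customers first, with probability one. The cost estimates below hold up to an additive $O(1/N)$, which accounts for the selected customers themselves.

Let $\mathcal E$ be the event that $F_3$ meets all three $Y$-groups.

* In every outcome, $\operatorname{cost}(F_3)\ge36\cdot118+3\cdot120=4608$.
* On $\mathcal E$, the set $F_2$ consists of customers from two different $Y$-groups, so
$$\operatorname{cost}(F_2)=24\cdot118+12\cdot120+2\cdot120+240=4752.$$
* Outside $\mathcal E$,
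$$\operatorname{cost}(F_2)\ge\operatorname{cost}(F_3)\ge24\cdot118+12\cdot120+3\cdot120=4632.$$

If $\Pr(\mathcal E)\ge1/2$, then $\mathbb E\operatorname{cost}(F_2)\ge4692=2\cdot2343+6$. Otherwise, $\mathbb E\operatorname{cost}(F_3)\ge4620=2\cdot2307+6$. In both cases the competitive ratio is at least $2+6/2343-O(1/N)$, which exceeds $2.002$ for large $N$. ∎

## References

1. D. Arthur and S. Vassilvitskii. k-means++: the advantages of careful seeding. *SODA*, 2007.
2. M. Chrobak and M. Hurand. Better bounds for incremental medians. *Theoretical Computer Science* 412, 2011.
3. M. Chrobak, C. Kenyon, J. Noga and N. E. Young. Incremental medians via online bidding. *Algorithmica* 50, 2008.
4. M. Degryse, I. Zaakour, C. Dürr and S. Angelopoulos. The Pareto frontier of randomized learning-augmented online bidding. arXiv:2605.06106, 2026.
5. R. A. Horn and C. R. Johnson. *Matrix Analysis*, 2nd edition. Cambridge University Press, 2013.
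6. K. Jain, M. Mahdian, E. Markakis, A. Saberi and V. V. Vazirani. Greedy facility location algorithms analyzed using dual fitting with factor-revealing LP. *Journal of the ACM* 50, 2003.
7. K. Jain and V. V. Vazirani. Approximation algorithms for metric facility location and k-median problems using the primal-dual schema and Lagrangian relaxation. *Journal of the ACM* 48, 2001.
8. C. Lee, D. Lee, J. Lee, Y. Shin and C. Yun. Optimal learning-augmented algorithm for online bidding. arXiv:2605.07349, 2026.
9. G. Lin, C. Nagarajan, R. Rajaraman and D. P. Williamson. A general approach for incremental approximation and hierarchical clustering. *SIAM Journal on Computing* 39, 2010. Preliminary version in *SODA*, 2006.
10. K. Makarychev, A. Reddy and L. Shan. Improved guarantees for k-means++ and k-means++ parallel. *NeurIPS*, 2020.
11. R. R. Mettu and C. G. Plaxton. The online median problem. *SIAM Journal on Computing* 32, 2003.
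12. OpenAI. The approximation threshold for metric k-median. Preprint, github.com/openai/math, September 2026.
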